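\documentclass[a4paper,english]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage{enumerate}

\title{Sobolev Inequalities for Differential Forms under a Lower Curvature Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{propA}{Proposition A}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\begin{abstract}
We estimate the constant in the $L^p$--$L^q$ Sobolev inequality for differential forms on a compact $n$-manifold with sectional curvature $\geq -1$ and diameter $\leq D$. Whenever the inequality holds, endpoints included, this constant is bounded by a negative power of the volume. For exact forms of degree $1$, $2$, $n-1$ or $n$, the power depends only on $n$. In every other degree the best power grows exponentially with $D$.
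\end{abstract}

\maketitle

\section{Introduction}

We begin with the main result. Manifolds are connected, without boundary and of dimension $n\geq 2$, and $K$ is the sectional curvature. A triple $(k,p,q)$ with $1\leq k\leq n$ and $1\leq p,q\leq\infty$ is called \emph{admissible} if
\[
 \frac1p-\frac1q\leq\frac1n \qquad\text{and}\qquad (k,p,q)\neq(1,n,\infty),\ \Big(n,1,\frac n{n-1}\Big).
\]

\begin{thm}\label{th.main}
Let $(M,g)$ be a compact Riemannian $n$-manifold with $K\geq-1$ and $\diam M\leq D$, and let $(k,p,q)$ be admissible. Every $(k-1)$-form $\theta\in L^q$ with $d\theta\in L^p$ satisfies
\begin{equation}\label{eq.main}
 \inf_{\zeta}\|\theta-\zeta\|_{q}\leq C\,\vol(M)^{-N}\,\|d\theta\|_{p},
\end{equation}
where $\zeta$ runs over the closed forms in $L^q$, $C=C(n,p,q,D)$ and
\[
 N=\begin{cases} c(n) & \text{if } k\in\{1,2,n-1,n\},\\
 c(n)\,e^{(n-1)D} & \text{if } 3\leq k\leq n-2.\end{cases}
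\]
If the triple is not admissible, the inequality fails for every constant.
\end{thm}

For $1<p,q<\infty$, and with an unspecified constant depending on $(M,g)$, this is Theorem 1.1 of Gol'dshtein and Troyanov \cite{GT}. The endpoint inequalities in Euclidean space are due to Bourgain and Brezis \cite{BB}; see also \cite{VS,LS}. The case $k=1$ and its dual $k=n$ are classical, even under a Ricci bound. The new point is the size of the constant in the other degrees.

\medskip

This constant has mostly been studied for $p=q=2$, where it is given by an eigenvalue of the Hodge Laplacian. Colbois and Courtois \cite{CC} showed that, with bounded curvature and diameter, it can blow up, but only if the volume tends to zero. Lott \cite{Lott} suggested that a lower curvature bound should suffice. This was recently confirmed by Honda and Mondino and by Galaz-Garc\'{\i}a and Tadman, using the bi-Lipschitz stability theorem; see \cite[Corollary B and Theorem 2.10]{GGT} and the references there. Stability applies to other exponents as well, but this compactness argument gives no rate in the volume.

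A bound by a power of the injectivity radius, for $|K|\leq 1$, was stated by Chanillo and Tr\`eves \cite{CT}. Mantuano \cite{Man} found an error in the proof and established a weaker bound, and Jammes \cite{Jam} gave counterexamples. Jammes also asked whether the first positive eigenvalue is at least of the order of $\vol(M)^2$ under collapse, and proved this for $1$-forms on principal torus bundles close to a fixed base. As far as we know, no general polynomial bound was available, even for $p=q=2$ and $|K|\leq1$.

\medskip

The second result shows that the two cases in Theorem \ref{th.main} really differ, and that the exponential growth of $N$ cannot be avoided. It answers the question of Jammes negatively in dimensions $n\geq5$.

\begin{thm}\label{th.sharp}
There are absolute constants $c,D_0>0$ with the following property. If $3\leq k\leq n-2$ and $D\geq D_0$, there are compact $n$-manifolds $M_i$ with $|K|\leq1$, $\diam M_i\leq D$ and $\vol(M_i)\to0$, on which the best constant in front of $\|d\theta\|_p$ in (\ref{eq.main}) is at least $\vol(M_i)^{-e^{cD}}$, for all $p,q$.
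\end{thm}

We do not determine the best value of $c(n)$. In particular, we do not settle the question of Jammes for $1$-forms.

\medskip

The method also gives a vanishing theorem for the $L_{q,p}$-cohomology of non compact manifolds. Earlier results of this kind, such as \cite{Li}, assume bounds on the Weitzenb\"ock curvature.

\begin{thm}\label{th.open}
Let $M$ be complete, with $K\geq0$ and $\vol B(x,r)\geq vr^n$ for all $x$ and $r$, where $0<v\leq1/2$. Let $(k,p,q)$ be admissible with $\frac1p-\frac1q=\frac1n$. Then every closed $k$-form $\omega\in L^p$ has a primitive $\theta$ with
\[
 \|\theta\|_q\leq C(n,p)\,v^{-c(n)}\|\omega\|_p .
\]
In particular $H^k_{q,p}(M)=0$.
\end{thm}

Theorems \ref{th.main} and \ref{th.open} are proved in section \ref{sec.proofs}, and Theorem \ref{th.sharp} in section \ref{sec.bundles}.

\medskip

{\footnotesize
\begin{enumerate}
\item[\textbf{Content}]
\item[1.] Introduction
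\item[2.] Definitions
\item[3.] Some elementary properties of the Sobolev constant
\item[4.] Lipschitz deformations
\item[5.] Chain maps of small rank
\item[6.] Whitney forms
\item[7.] Bounded primitives
\item[8.] The homotopy operator
\item[9.] Proof of Theorems \ref{th.main} and \ref{th.open}
\item[10.] The Sobolev constant of some circle bundles
\item[11.] Relation with the Hodge Laplacian
\item[Appendix.] The case of a Ricci lower bound
\end{enumerate}
}

\medskip

Here is the plan of the proof. After discretization, finding a primitive means solving an integer linear system. Cramer's rule then loses a factor exponential in the rank of the system, and on a collapsed manifold this rank is large. In sections 4 and 5 we reduce the rank to a number independent of the volume, at polynomial cost. This is a quantitative form of Gromov's Betti number theorem \cite{Gro} and of its refinement by Weiss \cite{Wei}. Sections 6 and 7 deduce the case $p=q=\infty$. In section 8 we use that case at every scale to build a homotopy operator dominated by a Riesz potential, which gives all other exponents. For functions, the passage from local contractibility to such a kernel is due to Semmes \cite{Sem}. The appendix shows that sectional curvature cannot be replaced by Ricci curvature.

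\section{Definitions}

We write $|xy|$ for the distance, $B(x,r)$ for the open ball and $p'$ for the exponent conjugate to $p$. Exterior differentials are weak differentials. As in \cite{GT}, $Z^k_p(M)$ is the space of closed $k$-forms in $L^p$, $\Omega^{k}_{q,p}(M)$ is the space of $k$-forms in $L^q$ with differential in $L^p$, and $H^k_{q,p}(M)=Z^k_p(M)/d\Omega^{k-1}_{q,p}(M)$.

\begin{defn}
The \emph{Sobolev constant} $S^k_{q,p}(M)$ is the least $S\in[0,\infty]$ such that
\[
 \inf_{\zeta\in Z^{k-1}_q(M)}\|\theta-\zeta\|_q\leq S\|d\theta\|_p\qquad\text{for all }\theta\in\Omega^{k-1}_{q,p}(M).
\]
\end{defn}

\begin{defn}
For $V\geq2$, $\mathcal M(n,V)$ is the class of complete oriented $n$-manifolds with $K\geq-1$ and $\vol B(x,1)\geq1/V$ for all $x$.
\end{defn}

In sections 4 to 8 we assume $M\in\mathcal M(n,V)$. There, $C$ and $N$ denote constants depending only on $n$, and $\Lambda$ denotes a quantity between $1$ and $V^N$. These symbols may change from line to line, unless they carry a subscript. Since $V\geq2$, we can absorb $C$ into $\Lambda$.

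For $s\leq r\leq10$, the Bishop--Gromov theorem gives
\begin{equation}\label{eq.vol}
 r^n/(CV)\leq\vol B(x,r)\leq Cr^n,
\end{equation}
and an $s$-separated subset of $B(x,r)$ has at most $C(r/s)^n$ points.

On an oriented manifold we identify a $k$-form $\omega$ with the $(n-k)$-current $\eta\mapsto\int\omega\wedge\eta$. Then $\partial\omega=(-1)^{k+1}d\omega$.

\section{Some elementary properties of the Sobolev constant}

\subsection{Regularization.}
We use de Rham's smoothing operators $\mathcal R_i$ on compactly supported currents (\cite[\S15]{dR}, \cite[\S12]{GT}). They are averages of pull-backs by diffeomorphisms which tend to the identity in $C^1$. Hence they commute with $d$, preserve the integral of $n$-forms and enlarge supports by $o(1)$. They increase the mass and every $L^p$ norm by a factor at most $1+o(1)$, and $\mathcal R_i\omega\to\omega$ in $L^p$ if $\omega\in L^p$ and $p<\infty$.

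\subsection{Duality.}

\begin{lem}\label{lem.dual}
If $M$ is compact and oriented, then
\[
 S^k_{q,p}(M)=\sup\Big\{\Big|\int_M\theta\wedge d\eta\Big| \;:\; \|d\theta\|_p\leq1,\ \|d\eta\|_{q'}\leq1\Big\},
\]
where $\theta,\eta$ are smooth forms of degrees $k-1$ and $n-k$. In particular $S^k_{q,p}(M)=S^{n-k+1}_{p',q'}(M)$.
\end{lem}

\textbf{Proof} Call the supremum $S^*$. Closed forms annihilate $d\eta$, so $S^*\leq S^k_{q,p}$ by H\"older's inequality. Conversely, let $\theta\in\Omega^{k-1}_{q,p}$. By regularization, $|\int\theta\wedge d\eta|\leq S^*\|d\theta\|_p\|d\eta\|_{q'}$ for all smooth $\eta$. If $q>1$, the Hahn--Banach theorem gives $\theta'$ with $\theta-\theta'$ closed and $\|\theta'\|_q\leq S^*\|d\theta\|_p$. If $q=1$, it gives a current $\theta'$ with the same bound on its mass, and we use the closed forms $\mathcal R_i(\theta-\theta')$. \qed

\begin{prop}\label{pr.nec}
If $(k,p,q)$ is not admissible, then $S^k_{q,p}(M)=\infty$ for every $M$.
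\end{prop}

\textbf{Proof} For $\theta,\eta$ supported in a coordinate ball we have, as above,
\[
 \Big|\int\theta\wedge d\eta\Big|\leq S^k_{q,p}\,\|d\theta\|_p\|d\eta\|_{q'}.
\]
Pulling back by $x\mapsto x/t$ preserves the integral and makes the product of norms $O(t^{n/p-n/q-1})$ as $t\to0$. This settles the case $\frac1p-\frac1q>\frac1n$.

For $(1,n,\infty)$, take a function $\theta$ with $\|d\theta\|_n\leq1$ which is arbitrarily large near a point. Take $\eta$ such that $d\eta$ is the difference of two bumps of unit mass, one near that point and one where $\theta=0$. Exchanging $\theta$ and $\eta$ gives the last case. \qed

\section{Lipschitz deformations}

By Hessian comparison, the function $u=|z\,\cdot|$ satisfies $u''\leq\coth u\leq1+1/u$ along unit speed geodesics avoiding $z$, in the sense of distributions. We also use the smoothing theorem of Greene and Wu \cite[\S2]{GW}: if $f$ is $\ell$-Lipschitz on an open set and $f''\leq\lambda$ along unit speed geodesics, then on compact subsets $f$ is a uniform limit of smooth functions with gradient at most $\ell+o(1)$ and Hessian at most $\lambda+o(1)$. Orientation plays no role in this section.

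\subsection{Contraction of small sets.}
The next lemma combines Perelman's concave functions \cite{Per} with a volume argument of Grove and Petersen \cite{GP}. A qualitative version is in \cite{MY}.

\begin{lem}\label{lem.contr}
There is $L=CV^3\geq1$ such that every nonempty set $E\subset M$ with $\diam E\leq s\leq1/L$ admits a homotopy $F:[0,1]\times E\to M$ from the inclusion to a constant map, with
\[
 |F_t(x)F_{t'}(x')|\leq|xx'|+Ls|t-t'|.
\]
\end{lem}

\textbf{Proof} Fix $x_0\in E$, and let $\xi$ be a unit vector at a point $x\in B(x_0,1)$. For almost every $z$ there is a unique minimal geodesic from $x$ to $z$, with direction $\xi_z$. By Bishop's inequality, the points $z\in B(x_0,1)$ with $|\langle\xi_z,\xi\rangle|\leq a$ fill a volume at most $Ca$. We can therefore choose $a=1/(CV)$ so that this set and $B(x_0,2a)$ together occupy at most half of $B(x_0,1)$. The mean of $\langle\xi_z,\xi\rangle^2$ over $Z=B(x_0,1)\setminus B(x_0,2a)$ is then at least $a^2/2$.

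Put $\rho=20s$. For a suitable $L$ we have $\rho\leq a^3/16$. On $B(x_0,\rho)$ define
\[
 u_z(x)=|zx|-|zx_0|,\qquad f(x)=\frac1{\vol Z}\int_Z\Big(u_z(x)-\frac{u_z(x)^2}{2\rho}\Big)\,dz .
\]
Since $0\leq1-u_z/\rho\leq2$, the function $f$ is $2$-Lipschitz. Along a unit speed geodesic $u_z''\leq2/a$, so the integrand has second derivative at most $4/a-(u_z')^2/\rho$. Averaging gives
\[
 f''\leq\frac4a-\frac{a^2}{2\rho}\leq-\frac{a^2}{4\rho}.
\]
Smooth $f$ on $B(x_0,10s)$ so that $|\nabla f|\leq3$ and $\Hess f\leq-a^2/(160s)$, and follow the flow of $\nabla f$ for time $s$. Minimal geodesics between points of $E$ stay in $B(x_0,5s)$ during the flow. Their lengths decrease, and at the end they have been multiplied by at most $\lambda=e^{-a^2/160}$.

Now repeat the construction with the image of $E$ and with $\lambda s$ in place of $s$, and so on. The total time is $s/(1-\lambda)\leq Cs/a^2$, the speed is at most $3$, and the images converge to a point. Rescaling time gives $F$. \qed

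\subsection{Compression of balls.}
We use a coarse variant of the critical points of \cite{Gro}. Put $\delta=10^{-4}$. A point $x$ is \emph{critical for} $y$ if $t=|xy|\in(0,4]$ and no point $z$ satisfies both $|yz|=2t$ and $|xz|\leq(1+\delta)t$.

\begin{lem}\label{lem.few}
If $x_1,\dots,x_l$ are critical for $y$ and $|yx_{i+1}|\geq2|yx_i|$ for all $i$, then $l\leq C$.
\end{lem}

\textbf{Proof} Choose minimal geodesics $\gamma_i$ from $y$ to $x_i$. Let $i<j$, let $\alpha$ be the angle between $\gamma_i$ and $\gamma_j$, and put $t=|yx_i|$ and $z=\gamma_j(2t)$. Toponogov's theorem gives $|x_iz|\leq\alpha\sinh t+t\leq(1+7\alpha)t$. Hence all these angles exceed $\delta/7$. \qed

\begin{lem}\label{lem.compr}
Let $r\leq1$, and assume that $A=\{x: r/4\leq|xy|\leq4r\}$ contains no critical point for $y$. Then there is a homotopy $F$ of $B(y,3r)$ in itself, from the identity to a map into $B(y,r/2)$, with
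\[
 |F_t(x)F_{t'}(x')|\leq C|xx'|+Cr|t-t'|.
\]
\end{lem}

\textbf{Proof} Cover $A$ by at most $C$ balls $B(x_i,\delta r/8)$ with $x_i\in A$. Take smooth functions $0\leq\phi_i\leq1$, equal to $1$ on these balls, supported in $B(x_i,\delta r/4)$, with $|d\phi_i|\leq C/r$. Put $t_i=|yx_i|$ and choose $z_i$ with $|yz_i|=2t_i$ and $|x_iz_i|\leq(1+\delta)t_i$. On $B(x_i,t_i/4)$, approximate $|z_i\,\cdot|$ within $\delta t_i$ by a smooth $f_i$ with $|\nabla f_i|\leq2$ and $\Hess f_i\leq10/t_i$.

Let $x\in B(x_i,\delta t_i)$, let $\gamma$ be any minimal geodesic from $x$ to $y$, and put $s=t_i/100$. We have $|z_ix|\leq(1+2\delta)t_i$ and $|z_i\gamma(s)|\geq2t_i-|y\gamma(s)|\geq(1-\delta)t_i+s$. Hence
\[
 s-5\delta t_i\leq f_i(\gamma(s))-f_i(x)\leq s\langle\nabla f_i,\dot\gamma(0)\rangle+5s^2/t_i ,
\]
which gives $\langle\nabla f_i,\dot\gamma(0)\rangle\geq1/2$.

By the first variation formula, the flow of $X=\sum\phi_i\nabla f_i$ decreases the distance to $y$ at a rate at least $1/2$ on $A$. Moreover $|X|\leq C$ and $\langle\nabla_\xi X,\xi\rangle\leq C|\xi|^2/r$ everywhere, so the flow at time $t\geq0$ is $e^{Ct/r}$-Lipschitz. We follow it for time $6r$. \qed

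\section{Chain maps of small rank}

For $U\subset M$, let $C_m(U,\eps)$ be the free abelian group on the \emph{simplices} $(x_0,\dots,x_m)\in U^{m+1}$ of diameter at most $\eps$. It carries the usual boundary $\partial$ and the $\ell^1$ norm $|\cdot|$. We write $\|\cdot\|$ for operator norms and $\iota$ for inclusions. Two maps $f_0,f_1$ of vertices have the prism operator
\begin{equation}\label{eq.prism}
 \Pi(x_0,\dots,x_m)=\sum_l(-1)^l(f_0x_0,\dots,f_0x_l,f_1x_l,\dots,f_1x_m),
\end{equation}
which satisfies $\partial\Pi+\Pi\partial=f_1-f_0$. Integer coefficients matter because of the following lemma.

\begin{lem}\label{lem.cramer}
Let $A:\Z^{(I)}\to\Z^{(J)}$ be a homomorphism of rank at most $\rho$ and norm at most $a$, where $a\geq1$. Every $z\in A(\R^{(I)})$ equals $Aw$ for a real vector $w$ with $|w|\leq\rho a^\rho|z|$.
\end{lem}

\textbf{Proof} Take an invertible square submatrix of maximal size. The corresponding columns of $A$ span the image, and Cramer's rule for the submatrix gives the coefficients of $z$. The denominator is a nonzero integer. Each numerator is at most the product of the $\ell^1$ norms of its columns. \qed

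\begin{defn}
A ball $B(x,r)$ is \emph{$N$-small} if for every $0<\eps\leq V^{-N}r$ there are homomorphisms
\[
 h:C_m(B(x,r),\eps)\to C_{m+1}(B(x,5r),V^N\eps),\qquad 0\leq m\leq n,
\]
such that $\|h\|\leq(r/\eps)^N$ and $R=\iota-\partial h-h\partial$ has rank at most $N$ in each degree $m\leq n$.
\end{defn}

We set $h=0$ in the other degrees, so that $R$ is a chain map. The property persists when $N$ increases.

\subsection{Coverings.}
Put $\kappa=4\cdot6^{n+1}$.

\begin{lem}\label{lem.cover}
Let $\kappa s\leq1$ and let $Y$ be a maximal $s$-separated subset of a bounded set $U$. Assume that $B(y,t)$ is $N$-small for all $y\in Y$ and $s\leq t\leq\kappa s$. Then there is $N'=N'(n,N)$ such that for $\eps\leq V^{-N'}s$ there are homomorphisms $h:C_m(U,\eps)\to C_{m+1}(M,V^{N'}\eps)$, $m\leq n$, with the following properties:
\begin{enumerate}[a.)]
\item $\|h\|\leq(s/\eps)^{N'}$;
\item $\iota-\partial h-h\partial$ has rank at most $N'\#Y$ in each degree $m\leq n$;
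\item every vertex of $h\sigma$ lies within $\kappa s$ of every vertex of $\sigma$.
\end{enumerate}
\end{lem}

\textbf{Proof} For $0\leq l\leq n+1$ put $t_l=3\cdot6^ls$ and $\eps_l=V^{lN}\eps$. For a simplex $\mathbf y=(y_0,\dots,y_a)$ of $C_*(Y,3s)$ put $U^l_{\mathbf y}=\bigcap_eB(y_e,t_l)$. Then
\[
 U^l_{\mathbf y}\subset B(y_0,t_l)\subset B(y_0,5t_l)\subset U^{l+1}_{\mathbf y}\qquad(l\leq n).
\]
The group $E^l=\bigoplus_{\mathbf y}\mathbf y\otimes C_*(U^l_{\mathbf y},\eps_l)$ is a subcomplex of $C_*(Y,3s)\otimes C_*(M,\eps_l)$. Define $H_l:E^l\to E^{l+1}$ by $H_l(\mathbf y\otimes c)=(-1)^a\mathbf y\otimes h_{y_0,l}c$, where $h_{y_0,l}$ is the homotopy of the ball $B(y_0,t_l)$ for the value $\eps_l$. Then
\[
 f_l:=\iota-\partial H_l-H_l\partial=R_l+S_l,
\]
where $R_l(\mathbf y\otimes c)=\mathbf y\otimes R_{y_0,l}c$ and $S_l$ lowers $a$ by one.

In total degree at most $n$ there are at most $C\#Y$ simplices $\mathbf y$, so $R_l$ has rank at most $CN\#Y$. In these degrees $S_n\cdots S_0=0$. Every other term in the expansion of $f=f_n\cdots f_0$ contains a factor $R_l$, so $f$ has rank at most $CN\#Y$ too. Since the $f_l$ are chain maps,
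\[
 \iota-f=\partial H+H\partial,\qquad H=\sum_{l=0}^n\iota H_lf_{l-1}\cdots f_0 .
\]

Choose $\pi:U\to Y$ with $|x\,\pi x|<s$. The Alexander--Whitney formula
\[
 \Delta(x_0,\dots,x_m)=\sum_a(\pi x_0,\dots,\pi x_a)\otimes(x_a,\dots,x_m)
\]
defines a chain map $C_*(U,\eps)\to E^0$. The map $\mathrm{pr}$ which sends $\mathbf y\otimes c$ to $c$ if $a=0$, and to $0$ otherwise, is also a chain map, and $\mathrm{pr}\,\Delta=\iota$. Put $h=\mathrm{pr}\,H\Delta$. Then $\iota-\partial h-h\partial=\mathrm{pr}\,f\Delta$, which gives (b).

Property (a) follows from $\|H_l\|\leq(\kappa s/\eps)^N$. Finally, the maps $H_l$ and $f_l$ only replace $\mathbf y$ by itself or by its faces. Thus every vertex of $h\sigma$ lies within $t_{n+1}$ of some $\pi x_e$, which gives (c). \qed

\subsection{All balls are small.}
The induction in the next proof is modelled on \cite{Gro}. Lemma \ref{lem.contr} lets us stop compressing after $O(\log V)$ steps, and this keeps the cost polynomial.

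\begin{prop}\label{pr.small}
There is $N=N(n)$ such that every ball of radius $r\leq1$ is $N$-small.
\end{prop}

\textbf{Proof} Say that $B(x,r)$ has \emph{depth} $l$ if every $y\in B(x,5r)$ has critical points $z_1,\dots,z_l$ with $|yz_1|\geq8r$ and $|yz_{j+1}|\geq2|yz_j|$. Every ball has depth $0$, and by Lemma \ref{lem.few} none has depth greater than $C$. We argue by descending induction. Assume the result for balls of depth $l+1$, and let $B=B(x,r)$ have depth $l$.

\smallskip

\textbf{Step 1} Put $r_i=2^{-i}r$ and $x_0=x$. Suppose that $r_i>r/(4L)$ and that some $y\in B(x_i,2r_i)$ has no critical point at a distance in $[r_i/4,4r_i]$. We then put $x_{i+1}=y$; otherwise we stop. Lemma \ref{lem.compr} deforms $B(x_i,r_i)$ into $B(x_{i+1},r_{i+1})$ inside $B(x_i,5r_i)$. Note also that $B(x_{i+1},5r_{i+1})\subset B(x_i,9r_i/2)$.

The process stops at an index $i$ with $2^i\leq8L$. If $r_i\leq r/(4L)$, we go on to contract $B(x_i,r_i)$ by Lemma \ref{lem.contr}, which moves points by at most $r/2$, and we let $E$ be the final point. Otherwise we put $E=B(x_i,r_i)$. Since $C^i\leq\Lambda$, we obtain in both cases a homotopy $F$ of $B$ in $B(x,5r)$, from the inclusion to a map into $E$, with
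\[
 |F_t(y)F_{t'}(y')|\leq\Lambda_*|yy'|+\Lambda_*r|t-t'|.
\]
Divide $[0,1]$ into $\lceil r/\eps\rceil$ equal intervals and add up the prisms (\ref{eq.prism}). This gives $h_0:C_m(B,\eps)\to C_{m+1}(B(x,5r),2\Lambda_*\eps)$ with $\iota-F_1=\partial h_0+h_0\partial$ and $\|h_0\|\leq Cr/\eps$.

\smallskip

\textbf{Step 2} If $E$ is a point, its chain groups have rank one and we put $h_1=0$. In the other case every $y\in B(x_i,2r_i)$ has a critical point at a distance in $[r_i/4,4r_i]$, which can be placed before its points $z_1,\dots,z_l$. Thus every ball centred in $E$ with radius at most $r_i/32$ has depth $l+1$. Lemma \ref{lem.cover} applies to $U=E$ with $s=r_i/(32\kappa)\geq r/\Lambda$ and $\#Y\leq C$. For $\eps\leq r/\Lambda$ it gives a homotopy $h_1$ on $C_*(E,\Lambda_*\eps)$, whose values have their vertices in $B(x_i,2r_i)\subset B(x,5r)$.

In both cases $h=h_0+h_1F_1$ satisfies
\[
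 \iota-\partial h-h\partial=(\iota-\partial h_1-h_1\partial)F_1 ,
\]
and the required bounds hold with a larger $N$ depending only on $n$. \qed

\medskip

Applying Lemma \ref{lem.cover} once more, with $s=r/\kappa$, we obtain:

\begin{cor}\label{cor.rank}
There is $N_0=N_0(n)$ with the following property. Let $U$ be covered by $\nu$ balls of radius $r\leq1$, and let $\eps\leq V^{-N_0}r$. Then there are homomorphisms $h:C_m(U,\eps)\to C_{m+1}(M,V^{N_0}\eps)$, $m\leq n$, such that $h$ and $R=\iota-\partial h-h\partial$ have norm at most $(r/\eps)^{N_0}$, the rank of $R$ in each degree $m\le n$ is at most $N_0\nu$, and every vertex of $h\sigma$ lies within $r$ of every vertex of $\sigma$.
\end{cor}

\section{Whitney forms}

This section is a multiscale version of Whitney's construction \cite{Whi}. For $j\geq0$ put $r_j=2^{-j}$ and fix a maximal $r_j$-separated set $X_j\subset M$. Fix a smooth partition of unity $\{\phi_a\}_{a\in X_j}$ with $\phi_a$ supported in $B(a,2r_j)$ and $|d\phi_a|\leq C/r_j$. We regard the sets $X_j$ as disjoint and put $\mathcal K_j=C_*(X_j\sqcup X_{j+1},4r_j)$.

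\begin{defn}
A \emph{realization} is a chain map $\Phi$ from $\sum_{j\geq j_0}\mathcal K_j$ to the currents on $M$ with two properties. It sends vertices to probability measures. For each $m$-simplex $\sigma\in\mathcal K_j$, the current $\Phi\sigma$ has mass at most $\Lambda r_j^m$ and is supported within $\Lambda r_j$ of each vertex of $\sigma$.
\end{defn}

The products $\psi_e=\phi_a\phi_b$, for $e=(a,b)\in X_j\times X_{j+1}$, form another partition of unity. For tuples $\sigma=(a_0,\dots,a_m)$ in $X_j$ and $\tau=(e_0,\dots,e_m)$ in $X_j\times X_{j+1}$, put
\[
 w_\sigma=\phi_{a_0}d\phi_{a_1}\wedge\dots\wedge d\phi_{a_m},\qquad
 w_\tau=\psi_{e_0}d\psi_{e_1}\wedge\dots\wedge d\psi_{e_m}.
\]
Sums over $\sigma$ or $\tau$ are restricted to the tuples for which the supports of these functions have a common point. Let $\Pi$ be the prism operator of the two projections of $X_j\times X_{j+1}$, so that $\Pi\tau\in\mathcal K_j$. Given a realization and a smooth compactly supported form $\eta$, we define
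\[
 P_j\eta=\sum_\sigma(\Phi\sigma)(\eta)\,w_\sigma,\qquad A_j\eta=\sum_\tau(\Phi\Pi\tau)(\eta)\,w_\tau .
\]

\begin{lem}\label{lem.whitney}
For $j\geq j_0$ we have
\[
 dP_j=P_jd,\qquad P_{j+1}-P_j=dA_j+A_jd,\qquad\|A_j\eta\|_\infty\leq\Lambda r_j\|\eta\|_\infty .
\]
Moreover $P_j\eta\to\eta$ weak-$*$ in $L^\infty$.
\end{lem}

\textbf{Proof} For any partition of unity and any cochain $c$, the relations $\sum\phi_a=1$ and $\sum d\phi_a=0$ give
\begin{equation}\label{eq.whitney}
 d\sum_\sigma c(\sigma)w_\sigma=\sum_{\sigma'} c(\partial\sigma')w_{\sigma'} .
\end{equation}
This proves the first identity. It also gives $(dA_j+A_jd)\eta=\sum_\tau\Phi(\Pi\partial\tau+\partial\Pi\tau)(\eta)w_\tau$. The sum of the $w_\tau$ over all $\tau$ with a given projection $\sigma$ is $w_\sigma$, so the right side equals $P_{j+1}\eta-P_j\eta$.

At any point at most $C$ terms are nonzero, and $|w_\sigma|,|w_\tau|\leq Cr_j^{-m}$. This gives the bound on $A_j$ and shows that $P_j\eta$ is bounded in $L^\infty$.

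It remains to prove that $P_j\eta\to\eta$ as currents. For functions the convergence is uniform. A form of positive degree is a finite sum of terms $f\,d\xi$, with $f$ and $\xi$ smooth and compactly supported. By the support condition,
\[
 P_j(f\,d\xi)=fP_jd\xi+O(r_j)=f\,dP_j\xi+O(r_j),
\]
and we conclude by induction on the degree. \qed

\section{Bounded primitives}

\begin{lem}\label{lem.straight}
There are $\Lambda_0=V^N$ and a chain map $\Sigma$ from $C_*(M,1/\Lambda_0)$ to integral currents, sending points to Dirac masses, with the following property. If $\sigma$ is an $m$-simplex of diameter at most $s$, then $\Sigma\sigma$ has mass at most $\Lambda_0s^m$ and is supported within $\Lambda_0s$ of each vertex of $\sigma$.
\end{lem}

\textbf{Proof} We use induction on $m\leq n+1$. The current $Z=\Sigma\partial\sigma$ is a cycle, of total weight zero if $m=1$. Its support has diameter at most $\Lambda\diam\sigma$. Contract this support by Lemma \ref{lem.contr} and put $\Sigma\sigma=-F_\#([0,1]\times Z)$. By the homotopy formula, $\partial\Sigma\sigma=Z$, and the mass is at most $\Lambda\diam\sigma$ times that of $Z$. All currents of dimension greater than $n$ vanish, so the induction ends there. \qed

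\medskip

In particular $\Sigma$ defines a realization whenever $4r_{j_0}\leq1/\Lambda_0$.

\begin{prop}\label{pr.infty}
Let $\beta$ be a smooth $(k-1)$-form with $\|d\beta\|_\infty\leq1$, where $1\leq k\leq n$.
\begin{enumerate}[A)]
\item If $\beta$ is supported in $B(x,r)$ and $r\leq1$, then $d\beta=d\gamma$ for a form $\gamma$ supported in $B(x,3r)$ with $\|\gamma\|_\infty\leq V^Nr$.
\item If $M$ is covered by $\nu$ unit balls, then $d\beta=d\gamma$ with $\|\gamma\|_\infty\leq V^{N\nu}$.
\item If $\diam M\leq D$ and $k\leq2$, then $d\beta=d\gamma$ with $\|\gamma\|_\infty\leq C(n,D)V^N$.
\end{enumerate}
\end{prop}

\textbf{Proof of A) and B)} Put $b(\sigma)=(\Sigma\sigma)(\beta)$. For a $k$-simplex $\sigma$ we have
\begin{equation}\label{eq.db}
 |b(\partial\sigma)|\leq\Lambda_0(\diam\sigma)^k .
\end{equation}
Suppose that $\eps=4r_{j_0}\leq1/\Lambda_0$, and that $c$ is a real cochain on $C_{k-1}(M,\eps)$ with $c\partial=b\partial$. Using the realization $\Sigma$, put
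\[
 \gamma=\sum_{\sigma\text{ in }X_{j_0}}c(\sigma)w_\sigma+\sum_{j\geq j_0}A_jd\beta .
\]
By (\ref{eq.whitney}), the first sum has differential $P_{j_0}d\beta$. Lemma \ref{lem.whitney} then gives
\begin{equation}\label{eq.gamma}
 d\gamma=d\beta,\qquad\|\gamma\|_\infty\leq C\eps^{1-k}\|c\|+\Lambda\eps .
\end{equation}
So it suffices to find a cochain $c$ of small norm.

For A), take the largest $\eps=4r_{j_0}$ with $100\Lambda_0V^{N_0}\eps\leq r$. Let $h$ and $R$ be given by Corollary \ref{cor.rank} for $U=B(x,3r)$. Let $\chi$ be the projection which kills the simplices having a vertex outside $B(x,3r/2)$. Then $b=b\chi$ on $C_{k-1}(M,V^{N_0}\eps)$.

The map $A=\chi\partial R$ on $C_k(U,\eps)$ has rank at most $N$ and norm at most $\Lambda$, and $\|bA\|\leq\Lambda r^k$ by (\ref{eq.db}). By Lemma \ref{lem.cramer}, $b$ has norm at most $\Lambda r^k$ on the real image of $A$. Let $b'$ be a Hahn--Banach extension of this restriction, and put
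\[
 c=b'\chi R+b\partial h\qquad\text{on }C_{k-1}(U,\eps).
\]
Then $\|c\|\leq\Lambda r^k$ and $c\partial=b\partial R+b\partial h\partial=b\partial$.

If $\sigma$ has a vertex outside $B(x,2.6\,r)$, then all vertices of $h\sigma$ and $R\sigma$ lie outside $B(x,3r/2)$, so $c(\sigma)=0$. We can thus extend $c$ by zero and keep the identity $c\partial=b\partial$ on all of $M$. The form $\gamma$ is supported in $B(x,3r)$, and (\ref{eq.gamma}) gives A).

For B) we argue in the same way with $U=M$, $r=1$ and $\chi=\mathrm{id}$. The rank is now at most $N_0\nu$, so Lemma \ref{lem.cramer} costs a factor $V^{N\nu}$. \qed

\medskip

For C) we move all short loops into a single ball, where the rank does not depend on $D$. Comparing short loops at different points up to bounded index is an idea from the work on the Margulis lemma; see \cite{KW}.

\medskip

\textbf{Proof of C)} Fix $x_0\in M$. If $k=1$, take $\gamma=\beta-\beta(x_0)$. Let $k=2$, and write $\lesssim$ for an inequality up to a factor $C(n,D)V^{N}$. A number $t_*=t_*(n,D)\leq1/10$ is defined in Step 2. We take the largest $\eps=4r_{j_0}$ with $100\Lambda_0V^{N_0}\eps\leq t_*$, so that $1/\eps\lesssim1$. By (\ref{eq.gamma}) and the Hahn--Banach theorem, it is enough to prove that
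\begin{equation}\label{eq.goal}
 |b(z)|\lesssim|z|\qquad\text{for every real boundary }z\in C_1(M,\eps)\otimes\R .
\end{equation}

\smallskip

\textbf{Step 1} Let $U$ be a unit ball, with $h$ and $R$ as in Corollary \ref{cor.rank}. A $1$-cycle $z$ of $C_*(U,\eps)$ satisfies $z-Rz=\partial hz$, so
\begin{equation}\label{eq.local}
 |b(z)-b(Rz)|\lesssim|z| .
\end{equation}
If $z$ bounds in $C_*(U,\eps)$, then $Rz$ is in the image of $\partial R$. Lemma \ref{lem.cramer} gives $Rz=\partial Rw$ with $|w|\lesssim|z|$, and so $|b(z)|\lesssim|z|$.

A \emph{polygon} of a loop is a cycle obtained by cutting the loop into $\lesssim1$ arcs of length at most $\eps$, and replacing each arc from $x$ to $y$ by $(x,y)$ or by $-(y,x)$. By subdivision, loops which are freely homotopic in $U$ have polygons which are homologous in $C_*(U,\eps)$.

\smallskip

\textbf{Step 2} Let $\tilde x$ be a lift of $x$ to the universal cover of $B(x,1)$. Closed balls about $\tilde x$ of radius less than $1$ are compact, so the Bishop--Gromov theorem applies to balls of radius $1/2$ centred in $\overline B(\tilde x,1/5)$. Hence, for $t\leq1/10$, a $t$-separated subset of $\overline B(\tilde x,1/5)$ has at most $P(t)=\lceil Ct^{-n}\rceil$ points.

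Let $\alpha$ be a loop at $x$ of length at most $1/(10P(t))$, and let $|xy|\leq1/10$. Choose a lift $\tilde y$ within $1/10$ of $\tilde x$. The points $\alpha^i\tilde y$, $0\leq i\leq P(t)$, lie in $\overline B(\tilde x,1/5)$, so two of them are less than $t$ apart. Therefore some power $\alpha^i$ with $1\leq i\leq P(t)$ is freely homotopic in $B(x,1)$ to a loop at $y$ of length at most $t$.

Put $t_0=1/10$, $t_{l+1}=1/(10P(t_l))$ and $t_*=t_{\lceil10D\rceil}$. Starting from a loop of length at most $t_*$, we apply this construction $\lceil10D\rceil$ times along a geodesic to $x_0$, and use Step 1 each time. The errors are added with coefficients depending only on $n$ and $D$, so the power of $V$ does not grow. Let $J=J(n,D)$ be a common multiple of all possible products of the exponents $i$. Then for each polygon $\lambda$ of a loop of length at most $t_*$ there is an integer cycle $\lambda'\in C_1(B(x_0,1),\eps)$ with
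\begin{equation}\label{eq.move}
 |\lambda'|\lesssim1,\qquad|Jb(\lambda)-b(\lambda')|\lesssim1 .
\end{equation}

\smallskip

\textbf{Step 3} Let $Y$ be a maximal $t_*/10$-separated set and $\pi:M\to Y$ a nearest point map. It induces a chain map $C_*(M,\eps)\to C_*(Y,t_*/3)$. Since $\#Y\leq C(n,D)$, there are an integer $J'\geq1$ and a homomorphism $u:C_1(Y,t_*/3)\to C_2(Y,t_*/3)$ with $\partial u\partial=J'\partial$ and $J',\|u\|\leq C(n,D)$.

Let $s(x,y)\in C_1(M,\eps)$ be a subdivided minimal geodesic from $x$ to $y$, and extend $s$ linearly. For an edge $e=(x,y)$ put
\[
 \lambda_e=s(\pi x,x)+e-s(\pi y,y)-s(\pi x,\pi y).
\]
Every real boundary $z=\sum z_ee$ satisfies
\[
 J'z=J'\sum z_e\lambda_e+s\partial u\pi z .
\]
The cycles $\lambda_e$, and the cycles $s\partial\tau$ for the $2$-simplices $\tau$ of $C_*(Y,t_*/3)$, are polygons of loops of length at most $t_*$. Replace each such polygon $\lambda$ on the right side by $\lambda'$. This defines a homomorphism $G$ from $C_1(M,\eps)$ to the integer cycles in $B(x_0,1)$, with $\|G\|\lesssim1$. Let $R$ be the map of Step 1 for this ball. By (\ref{eq.local}) and (\ref{eq.move}),
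\begin{equation}\label{eq.JJ}
 |JJ'b(z)-b(RGz)|\lesssim|z|\qquad\text{for every real boundary }z.
\end{equation}

The map $A=RG\partial$ on $C_2(M,\eps)$ has rank at most $N_0$ and norm $\lesssim1$. By (\ref{eq.db}) and (\ref{eq.JJ}), $\|bA\|\lesssim1$. For a real boundary $z$, Lemma \ref{lem.cramer} gives $RGz=Aw$ with $|w|\lesssim|z|$. Thus $|b(RGz)|\lesssim|z|$, and (\ref{eq.goal}) follows from (\ref{eq.JJ}). \qed

\medskip

Part A) implies a Poincar\'e Lemma with compact supports.

\begin{cor}\label{cor.poinc}
There is $\Lambda_1=V^N$ with the following property. Let $\alpha$ be a bounded closed $k$-form supported in $B(x,r)$, where $r\leq1/\Lambda_1$. If $k=n$, assume that $\int\alpha=0$. Then $\alpha=d\gamma$ for a form $\gamma$ supported in $B(x,\Lambda_1r)$ with $\|\gamma\|_\infty\leq\Lambda_1r\|\alpha\|_\infty$. For $k=0$ this means that $\alpha=0$.
\end{cor}

\textbf{Proof} The case $k=0$ holds because $B(x,r)\neq M$, by (\ref{eq.vol}). Let $k\geq1$ and suppose first that $\alpha$ is smooth. By Lemma \ref{lem.contr}, $B(x,r)$ is contractible in $B'=B(x,3Lr)$. So every closed $(n-k)$-form $\eta$ on $B'$ is exact or constant on $B(x,r)$, and $\int\alpha\wedge\eta=0$. By Poincar\'e duality, $\alpha=d\beta$ for a smooth $\beta$ with compact support in $B'$. Now apply Proposition \ref{pr.infty} A). In general, apply this to $\mathcal R_i\alpha$ and take a weak-$*$ limit of the primitives. \qed

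\section{The homotopy operator}

\begin{thm}\label{th.homotopy}
Let $M\in\mathcal M(n,V)$. There are linear operators $Q$ and $T$ on locally integrable forms, of degrees $0$ and $-1$, such that:
\begin{enumerate}[1.)]
\item if $\omega,d\omega\in L^1_{loc}$, then $dQ\omega=Qd\omega$ and $\omega=Q\omega+dT\omega+Td\omega$;
\item almost everywhere,
\[
 |Q\omega|(x)\leq V^N\int_{B(x,1)}|\omega|,\qquad|T\omega|(x)\leq V^N\int_{B(x,1)}\frac{|\omega|(y)}{|xy|^{n-1}}\,dy;
\]
\item if $\omega$ is closed and of degree at most $n-1$, then $\|T\omega\|_{n/(n-1)}\leq V^N\|\omega\|_1$.
\end{enumerate}
\end{thm}

Property 3 does not follow from property 2, because the Riesz potential of a Dirac mass is not in $L^{n/(n-1)}$. We need a lemma which ignores the scales where a measure looks like a Dirac mass. The use of a monotone energy for this purpose follows an idea of Stolyarov \cite{Sto}.

\begin{lem}\label{lem.measure}
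For a finite positive measure $\mu$ on $M$, put
\[
 a(x,r)=\inf_{z\in M}\frac1r\int_{B(x,r)}|yz|\,d\mu(y),\qquad G(x)=\sum_{j\geq0}r_j^{1-n}a(x,r_j).
\]
Then $\|G\|_{n/(n-1)}\leq C\mu(M)$.
\end{lem}

\textbf{Proof} Assume that $\mu(M)=1$, and fix $s=s(n)$ with $1<s<n/(n-1)$. Put
\[
 m(y,r)=\int\frac{r\,d\mu(y')}{r+|yy'|}\in(0,1],\qquad\dot m(y,r)=r\,\partial_rm=\int\frac{r|yy'|\,d\mu(y')}{(r+|yy'|)^2}.
\]
We have $a(x,r)\leq\mu(B(x,r))\leq2m(x,r)$, and $\frac13\leq m(y,r)/m(x,r)\leq3$ for $y\in B(x,2r)$. We claim that
\begin{equation}\label{eq.claim}
 a(x,r)^s\leq C\int_{B(x,2r)}m(y,r)^{s-2}\,\dot m(y,r)\,d\mu(y).
\end{equation}
If $\mu(B(x,2r))\geq m(x,r)/2$, we use the fact that $\dot m(y,r)\geq a(x,r)/16$ for all $y\in B(x,2r)$. Otherwise at least half of $m(x,r)$ comes from outside $B(x,2r)$, and then $\dot m(y,r)\geq m(x,r)/8$ for all $y\in B(x,r)$. In both cases the integral is at least $m(x,r)^{s-1}a(x,r)/C$, which proves (\ref{eq.claim}).

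Integrating in $x$ and using the upper bound in (\ref{eq.vol}), we get for $r\leq2$
\[
 r^{-n-1}\int_Ma(x,r)^s\,dx\leq C\,\frac{d}{dr}\int_Mm(y,r)^{s-1}d\mu(y).
\]
Hence $f(x)=\int_0^2a(x,r)^sr^{-n-1}dr$ satisfies $\int_M f\leq C$. Since $ra(x,r)$ is nondecreasing in $r$,
\[
 a(x,r_j)\leq C\min\{1,(f(x)r_j^n)^{1/s}\}.
\]
Split the sum defining $G$ at $r_j=f(x)^{-1/n}$. As $n/s>n-1>0$, both parts are dominated by geometric series, and $G\leq Cf^{(n-1)/n}$. \qed

\medskip

\textbf{Proof of Theorem \ref{th.homotopy}} We first build a realization $\Phi$ whose values are bounded forms, with
\begin{equation}\label{eq.diffuse}
 \|\Phi\sigma\|_\infty\leq\Lambda r_j^{m-n}\qquad\text{for every $m$-simplex }\sigma\in\mathcal K_j .
\end{equation}
For $a\in X_j$, let $\Phi a$ be the normalized volume form of $B(a,r_j)$. It satisfies (\ref{eq.diffuse}) by (\ref{eq.vol}). For $m=1,\dots,n+1$ in turn, we solve $\partial\Phi\sigma=\Phi\partial\sigma$ by Corollary \ref{cor.poinc}. A simplex lying in two consecutive complexes $\mathcal K_j$ is treated only once. Each step multiplies the constants by a power of $V$ which does not depend on $j$. So the corollary applies throughout, for all $j\geq j_0$, with some $r_{j_0}\geq1/\Lambda$. The mass bound follows from (\ref{eq.vol}) and (\ref{eq.diffuse}).

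Let $\omega$ be a $k$-form and $m=n-k$. The transposes of $P_j$ and $A_j$ are given by
\[
 P_j^t\omega=\sum_\sigma\Big(\int\omega\wedge w_\sigma\Big)\Phi\sigma,\qquad
 A_j^t\omega=\sum_\tau\Big(\int\omega\wedge w_\tau\Big)\Phi\Pi\tau .
\]
At a point $x$, at most $\Lambda$ terms contribute. All functions $\phi_a,\psi_e$ occurring in these terms are supported in $B(x,\Lambda_2r_j)$, where we may take $\Lambda_2\leq V^N$ to be a power of $2$. Increasing $j_0$, we assume that $\Lambda_2r_{j_0}\leq1$. Put
\[
 Q\omega=P^t_{j_0}\omega,\qquad T\omega=(-1)^k\sum_{j\geq j_0}A^t_j\omega .
\]
By (\ref{eq.diffuse}), $Q$ satisfies property 2, and
\[
 |A_j^t\omega|(x)\leq\Lambda r_j^{1-n}\int_{B(x,\Lambda_2r_j)}|\omega| .
\]
Summing over $j$ gives property 2 for $T$ and shows that the series converges in $L^1_{loc}$. Property 1 is the transpose of Lemma \ref{lem.whitney}.

Finally let $\omega$ be closed and $m\geq1$. Then $\int\omega\wedge d\psi_{e_1}\wedge\dots\wedge d\psi_{e_m}=0$. In $\int\omega\wedge w_\tau$ we may therefore replace $\psi_{e_0}(y)$ by $\psi_{e_0}(y)-\psi_{e_0}(z)$, for any $z\in M$. This difference is at most $C|yz|/r_j$ in absolute value. With $\mu=|\omega|\,d\vol$ and $r=\Lambda_2r_j$, we obtain
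\[
 |A^t_j\omega|(x)\leq\Lambda r^{1-n}a(x,r).
\]
Thus $|T\omega|\leq\Lambda G$, and Lemma \ref{lem.measure} gives property 3. \qed

\section{Proof of Theorems \ref{th.main} and \ref{th.open}}\label{sec.proofs}

By the upper bound in (\ref{eq.vol}), the kernel $|xy|^{1-n}$ restricted to $|xy|<1$ is bounded, uniformly in each variable, in weak $L^{n/(n-1)}$ and in $L^s$ for $1\leq s<n/(n-1)$. By Young's inequality it maps $L^p$ to $L^q$ when $0\leq\frac1p-\frac1q<\frac1n$. By the weak type Young inequality \cite[Theorem 6.36]{Fol} it also does so when $\frac1p-\frac1q=\frac1n$ and $1<p<n$. The norms depend only on $n,p,q$. With Theorem \ref{th.homotopy}, this gives
\begin{equation}\label{eq.T}
 \|T\omega\|_q\leq C(n,p,q)V^N\|\omega\|_p\qquad\text{for }\omega\in Z^k_p(M),
\end{equation}
for every admissible triple with $p\leq q$ and $(p,q)\neq(n,\infty)$.

\subsection{The case of compact manifolds.}
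The last assertion of Theorem \ref{th.main} is Proposition \ref{pr.nec}. By the Bishop--Gromov theorem, $\vol(M)\leq C(n,D)$, the manifold is covered by $\nu\leq C(n)e^{(n-1)D}$ unit balls, and all unit balls have volume at least $1/V$, where $V=C(n,D)/\vol(M)\geq2$.

We may assume that $M$ is oriented. Otherwise we pass to the orientation cover, for which $V$, $2\nu$ and $4D$ can replace $V$, $\nu$ and $D$, and we average $\zeta$ over the deck group.

Let $(k,p,q)$ be admissible with $(p,q)\neq(n,\infty)$, and let $C$ depend on $n,p,q,D$. By H\"older's inequality, (\ref{eq.T}) now holds for $q<p$ too. For $\theta\in\Omega^{k-1}_{q,p}(M)$ we have
\[
 d\theta=dQ\theta+dTd\theta,\qquad Q\theta\in L^\infty,\qquad\|dQ\theta\|_\infty\leq V^N\|d\theta\|_1 .
\]
Choose a bounded closed form $\zeta$ with $\|Q\theta-\zeta\|_\infty\leq(1+S^k_{\infty,\infty})V^N\|d\theta\|_1$. The form $Q\theta-\zeta+Td\theta$ differs from $\theta$ by a closed form in $L^q$. Therefore
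\begin{equation}\label{eq.reduce}
 S^k_{q,p}\leq CV^N(1+S^k_{\infty,\infty}),\qquad N=N(n).
\end{equation}

For $(p,q)=(n,\infty)$ we have $k\geq2$, so $l=n-k+1\leq n-1$. Lemma \ref{lem.dual} gives $S^k_{\infty,n}=S^l_{n',1}$ and $S^l_{\infty,\infty}=S^k_{1,1}$. Applying (\ref{eq.reduce}) to $S^l_{n',1}$ and then to $S^k_{1,1}$, we see that (\ref{eq.reduce}) holds in this case as well.

By Lemma \ref{lem.dual}, $S^k_{\infty,\infty}$ can be tested on smooth forms. Proposition \ref{pr.infty} B) thus gives $S^k_{\infty,\infty}\leq V^{N\nu}$, which proves the theorem for $3\leq k\leq n-2$. Part C) proves it for $k=1,2$. The degrees $n$ and $n-1$ follow from Lemma \ref{lem.dual}, since duality preserves admissibility. \qed

\subsection{The case of non compact manifolds.}
Let $M$ be as in Theorem \ref{th.open} and put $V=1/v$. Lemma \ref{lem.contr} applies to all the metrics $\rho^{-2}g$, so $M$ is simply connected, and in particular orientable. Theorem \ref{th.homotopy} for $\rho^{-2}g$ gives operators $Q_\rho,T_\rho$ which satisfy, in the metric $g$,
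\[
 |Q_\rho\omega|(x)\leq V^N\rho^{-n}\int_{B(x,\rho)}|\omega| .
\]
When $\frac1p-\frac1q=\frac1n$, the estimate (\ref{eq.T}) is scale invariant, so it holds for $T_\rho$ uniformly in $\rho$.

Let $\omega\in Z^k_p(M)$ with $p<n$. Then $\omega=Q_\rho\omega+dT_\rho\omega$, and $Q_\rho\omega\to0$ uniformly as $\rho\to\infty$. A weak limit of $T_\rho\omega$ in $L^q$ is the required primitive.

Now let $p=n$ and $k\geq2$, and let $\eta$ be a smooth $(n-k)$-form with compact support. The form $T_\rho\eta$ has compact support, and both it and its differential are bounded. By regularization, $\int\omega\wedge dT_\rho\eta=0$. Hence
\[
 \int\omega\wedge\eta=\int\omega\wedge Q_\rho\eta+\int\omega\wedge T_\rho d\eta .
\]
Here $\|Q_\rho\eta\|_{n'}=O(1/\rho)$, and $d\eta$ is closed of degree at most $n-1$. It follows that $|\int\omega\wedge\eta|\leq V^N\|\omega\|_n\|d\eta\|_1$. The Hahn--Banach theorem gives a primitive of $\omega$ bounded by $V^N\|\omega\|_n$. \qed

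\section{The Sobolev constant of some circle bundles}\label{sec.bundles}

We now prove Theorem \ref{th.sharp}. The examples are circle bundles for which multiplication by the Euler class is nearly singular. The base is built from a $3$-manifold with prescribed cup products, in the spirit of Sullivan \cite{Sul}. Fix an integer $b\geq1$ and put $\ell=2b+1$.

\medskip

\textbf{Step 1} \emph{A chain of tori.} In the torus $(\R/\Z)^3$, consider the disjoint circles $c_2=\{t_1=t_3=\frac12\}$ and $c_3=\{t_1=t_2=\frac34\}$. Take copies $T_1,\dots,T_\ell$ of this torus. For $i<\ell$, remove thin tubes around $c_3\subset T_i$ and $c_2\subset T_{i+1}$. Glue the two boundaries so that $t_3$ matches $t_2$, meridians match meridians, and the orientations agree. Call the resulting closed manifold $Y$.

Let $\chi$ be a smooth function on $\R/\Z$ with support in $(0,\frac14)$ and integral $1$. Put $u_i=\chi(t_1)dt_1$ on $T_i$. For $0\leq i\leq\ell$, put $z_i=\chi(t_3)dt_3$ on $T_i$ and $z_i=\chi(t_2)dt_2$ on $T_{i+1}$, whenever these tori exist. Extended by zero, these are closed $1$-forms on $Y$ with integer periods.

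In each piece, the meridians bound the punctured tori $\{t_2=0\}$ and $\{t_3=0\}$. So each piece has first homology $\Z^3$, and by Mayer--Vietoris the $u_i$ and $z_i$ form a basis of $H^1(Y;\R)$. Up to order, their only nonzero triple products are $\int u_i\wedge z_{i-1}\wedge z_i=1$. By Poincar\'e duality,
\begin{equation}\label{eq.rel}
 [u_i\wedge z_{i-1}]=-[u_{i+1}\wedge z_{i+1}],\qquad1\leq i<\ell .
\end{equation}
For a large integer $L$, put
\[
 u=\sum_{i\text{ odd}}u_i+L\sum_{i\text{ even}}u_i,\qquad x=\sum_{j=0}^bL^{b-j}z_{2j},\qquad y=\sum_{j=0}^bL^jz_{2j+1}.
\]
By (\ref{eq.rel}), the sums $[u\wedge x]$ and $[u\wedge y]$ telescope. We obtain $1$-forms $\xi,\xi'$ with
\begin{equation}\label{eq.tele}
 u\wedge x=u_\ell\wedge z_{\ell-1}+d\xi,\quad u\wedge y=u_1\wedge z_1+d\xi',\quad\int x\wedge u_1\wedge z_1=-L^b .
\end{equation}

\medskip

\textbf{Step 2} \emph{Reducing the diameter.} Remove from each $T_i$ a small ball around $(\frac13,\frac13,\frac13)$. The forms $u_i,z_i$ vanish near these balls. After subtracting exact forms, so do $\xi$ and $\xi'$.

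Take a trivalent tree with $\ell$ leaves and diameter $O(\log\ell)$. Replace its inner vertices by $3$-spheres with three holes, and glue them along the edges. Attach the $\ell$ remaining boundary spheres to the holes in $Y$, respecting orientations. All our forms extend by zero to the resulting closed manifold $Y'$, and (\ref{eq.tele}) still holds.

The manifold $Y'$ is assembled from a finite list of pieces which does not depend on $b$. On these pieces we fix metrics with $|K|\leq1/2$ which are products near the boundary and match under the gluings. Then $\diam Y'=O(\log\ell)$.

\medskip

\textbf{Step 3} \emph{The bundle.} Let $B=Y'\times(\R/\Z)^{n-4}$, where the torus has coordinates $s,s_1,\dots,s_{n-5}$ and a flat metric of diameter at most $1$. Let $M_L\to B$ be a principal $\R/\Z$-bundle with a connection form $A$ such that $dA=ds\wedge u$. Give it the metric $g_B+L^{-4}A^2$.

The form $L^{-2}dA$ tends to $0$ in $C^1$ as $L\to\infty$. By O'Neill's formulas, $|K|\leq1$ on $M_L$ for large $L$. Also $\vol M_L=L^{-2}\vol B$ and $\diam M_L\leq C_0\log\ell$, where $C_0$ is an absolute constant.

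Put $\sigma=ds_1\wedge\dots\wedge ds_{k-3}$ and $\sigma'=ds_{k-2}\wedge\dots\wedge ds_{n-5}$, and define
\[
 \theta=(A\wedge x+ds\wedge\xi)\wedge\sigma,\qquad\eta=(A\wedge y+ds\wedge\xi')\wedge\sigma' .
\]
These forms have degrees $k-1$ and $n-k$. By (\ref{eq.tele}),
\[
 d\theta=ds\wedge u_\ell\wedge z_{\ell-1}\wedge\sigma,\qquad d\eta=ds\wedge u_1\wedge z_1\wedge\sigma',\qquad\Big|\int_{M_L}\theta\wedge d\eta\Big|=L^b .
\]
The forms $d\theta$ and $d\eta$ are bounded independently of $L$. Lemma \ref{lem.dual} therefore gives $S^k_{q,p}(M_L)\geq\vol(M_L)^{-b/3}$ for all $p,q$ and all large $L$. We finish by choosing the largest $b$ with $C_0\log(2b+1)\leq D$. \qed

\section{Relation with the Hodge Laplacian}

Let $\lambda^{(j)}(M)$ be the first positive eigenvalue of the Laplacian on $j$-forms, $1\leq j\leq n-1$. By the Hodge decomposition,
\[
 \lambda^{(j)}(M)=\max\{S^j_{2,2}(M),S^{j+1}_{2,2}(M)\}^{-2}.
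\]
Theorems \ref{th.main} and \ref{th.sharp} thus give the following statement.

\begin{cor}
If $M$ is compact, $K\geq-1$ and $\diam M\leq D$, then
\[
 \lambda^{(j)}(M)\geq c(n,D)\vol(M)^{N},\qquad N=c(n)e^{(n-1)D}.
\]
The exponent can be chosen independent of $D$ if and only if $n\leq4$ or $j\in\{1,n-1\}$. In the other cases it must be at least $e^{cD}$ for $D\geq D_0$, even when $|K|\leq1$.
\end{cor}

\section*{Appendix: The case of a Ricci lower bound}

With a lower bound on the Ricci curvature and the volume, and an upper bound on the diameter, $\lambda^{(1)}$ is bounded below \cite{Ric}. Ann\'e and Takahashi \cite{AT} expected this to fail in the intermediate degrees. The following example shows that Theorem \ref{th.main} does fail under a Ricci bound, even without collapse. The metrics degenerate in the same way as the Einstein metrics of B\"ohm \cite{Boh}.

\begin{propA}
Let $3\leq k\leq n-2$. There are metrics $g_\lambda$ on $S^n$ with $\mathrm{Ric}\geq-C$, $\diam\leq C$ and $\vol\geq1/C$, such that $S^k_{q,p}(S^n,g_\lambda)\to\infty$ as $\lambda\to0$ whenever $p\leq n/k$ or $q\geq n/(k-1)$.
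\end{propA}

This covers every pair with $\frac1p-\frac1q=\frac1n$. It also covers $p=q=2$ when $k=3$ and $n\geq6$.

\medskip

\textbf{Proof} Put $a=k-1\geq2$ and $b=n-k\geq2$. The Ricci eigenvalues of $dt^2+f^2g_{S^a}+h^2g_{S^b}$ are $-af''/f-bh''/h$ and
\[
 -\frac{f''}f+(a-1)\frac{1-f'^2}{f^2}-b\frac{f'h'}{fh},\qquad
 -\frac{h''}h+(b-1)\frac{1-h'^2}{h^2}-a\frac{f'h'}{fh}.
\]
Take $h$ concave on $[0,\infty)$, with $h=t$ near $0$, $h'\leq1/(2n)$ on $[1,\infty)$, $h''<0$ on $[1,2]$, and $h'$ a positive constant on $[3,\infty)$. Take $f=1+\eps f_0$, where $f_0$ is convex, $f_0=0$ on $[0,1]$ and $f_0'=1$ on $[2,\infty)$.

For a small fixed $\eps>0$ all three eigenvalues are nonnegative. On $[0,1]$ this is clear, and on $[1,2]$ it follows by continuity from the case $\eps=0$. On $[2,\infty)$ it follows from $f'/f\leq1/t\leq1/h$ and $h'/h\leq1/t\leq1/f$.

To define $g_\lambda$, use the functions $\lambda f(t/\lambda)$ and $\lambda h(t/\lambda)$ for $t\in[0,1]$. For $t\in[2,3]$, use the same construction in the variable $3-t$, with the two spheres exchanged. On $[1,2]$, interpolate with a fixed cutoff. This gives a smooth metric on $S^n$. The warping functions converge smoothly on compact subsets of $(0,3)$, and the geometric bounds follow. Their limits are positive multiples of $t$ on $(0,1]$ and of $3-t$ on $[2,3)$.

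Let $\sigma_a,\sigma_b$ be the normalized volume forms of the two spheres. Put $\theta=\chi(t)\sigma_a$ and $\eta=\psi(t)\sigma_b$, where $\psi$ passes from $0$ to $1$ inside $(0,1)$ and $\chi$ passes from $1$ to $0$ inside $(2,3)$. These forms are smooth and $|\int\theta\wedge d\eta|=1$. For fixed $\chi$ and $\psi$, all norms of $d\theta$ and $d\eta$ converge as $\lambda\to0$. For finite $p$ and $q'$ we have
\[
 \|d\theta\|_p^p\to c\int_2^3|\chi'|^p(3-t)^{n-1-ap}dt,\qquad
 \|d\eta\|_{q'}^{q'}\to c'\int_0^1|\psi'|^{q'}t^{n-1-bq'}dt .
\]
If $p\leq n/k$, then $n-1-ap\geq p-1$, with strict inequality when $p=1$. A logarithmic cutoff near $t=3$ then makes the first integral arbitrarily small. If $q\geq n/(k-1)$, the same holds for the second integral near $t=0$. Lemma \ref{lem.dual} concludes the proof. \qed

\end{document}
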